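\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\mean}{\mathsf{m}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\keywords{Lipschitz-volume rigidity, metric manifolds, scalar curvature}
\subjclass[2020]{Primary 53C23; Secondary 53C24, 28A75}
\title{Local volume rigidity for metric tori and spheres}
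\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the torus rigidity theorem of scalar curvature geometry for metric manifolds, with scalar curvature defined by the Hausdorff measure of small balls. If such a space has non-negative scalar curvature and maps to the torus with non-zero degree, then it is a flat torus in its length metric. The only regularity assumption is that the rectifiable part has Euclidean tangent norms. We also prove the corresponding Lipschitz rigidity theorem for the sphere.
\end{abstract}

\maketitle

\section{Introduction}

Lipschitz-volume rigidity says that a $1$-Lipschitz map of non-zero degree between closed Riemannian manifolds of the same volume is an isometry. For tori and spheres, one can replace the total volume by the volume of small balls, that is, by scalar curvature. The resulting statements lie much deeper.

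\begin{theorem}\label{thm:classic}
Let $n\geq 2$ and let $X$ be a closed, oriented, connected Riemannian $n$-manifold.
\begin{enumerate}
\item If $\scal\geq 0$ and $X$ maps to $\R^n/\Z^n$ with non-zero degree, then $X$ is a flat torus.
\item If $\scal\geq n(n-1)$, then every smooth $1$-Lipschitz map of non-zero degree from $X$ to the unit sphere $S^n$ is an isometry.
\end{enumerate}
\end{theorem}

The first part is the solution of Geroch's conjecture by Schoen--Yau \cite{SY1,SY2} and Gromov--Lawson \cite{GL}. The second is due to Llarull \cite{Ll} for spin manifolds and to Wang--Wang--Xie--Zhu \cite{WWXZ} in general.

By a \emph{metric $n$-manifold} we mean a metric space homeomorphic to a closed, oriented, connected topological $n$-manifold. Marti \cite{Ma}, building on \cite{BMW,Zu}, proved Lipschitz-volume rigidity for metric manifolds in which porous sets are negligible. The purpose of this article is to bring Theorem~\ref{thm:classic} to metric manifolds as well. We use Gromov's volumic definition of scalar curvature \cite{Gr1,De} in a uniform version. We write $\scal(X)\geq\kappa$ if
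\begin{equation}\label{eq:scal}
\sup_{x\in X}\Ha^n(B(x,r))\leq \omega_nr^n\Big(1-\frac{\kappa}{6(n+2)}r^2+o(r^2)\Big)\qquad\text{as } r\to0,
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball. On closed Riemannian manifolds this is the usual condition. We call $X$ \emph{infinitesimally Euclidean} if almost all tangent norms of its rectifiable part come from inner products. Examples are continuous Riemannian metrics, Euclidean polyhedra, Alexandrov spaces and subsets of Hilbert space. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq2$ and let $X$ be an infinitesimally Euclidean metric $n$-manifold with $\scal(X)\geq0$. Suppose that there is a continuous map $X\to\R^n/\Z^n$ of non-zero degree. Then there is a homeomorphism from a flat torus onto $X$ which preserves $\Ha^n$ and the length of curves. In particular, if $X$ is a length space, then $X$ is isometric to a flat torus.
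\end{theorem}

If $\Ha^n(B(x,r))\leq\omega_nr^n$ for all $x$ and all $r$ below some $r_0>0$, then the homeomorphism is a local isometry. It need not be a global one, since the hypotheses survive truncation of the metric. For the sphere we obtain a local form of Lipschitz-volume rigidity.

\begin{theorem}\label{thm:sphere}
Let $n\geq3$ and let $X$ be an infinitesimally Euclidean metric $n$-manifold with $\scal(X)\geq n(n-1)$. Then every $1$-Lipschitz map $X\to S^n$ of non-zero degree is an isometric homeomorphism.
\end{theorem}

We do not assume that $X$ is smoothable, spin, rectifiable or doubling, or that it supports a Poincar\'e inequality. There is no condition on porous sets and no lower bound on the measure of balls. We leave open whether non-Euclidean tangent norms can be allowed.

Theorem~\ref{thm:classic} has been extended in several ways to singular metrics. There are versions for continuous or Sobolev Riemannian metrics on smooth manifolds \cite{BG,CHS,LT}. There are also rigidity and non-existence results for metrics that are smooth outside a small set \cite{BZ,CHSS,LM,WWX}. These works use the Ricci flow, Dirac operators or minimal hypersurfaces, and so need a smooth structure on most of the space. For Riemannian surfaces, Chodosh--Vikman \cite{CV} proved a version of Geroch's conjecture for balls of a fixed radius. Other approaches to scalar curvature on metric spaces appear in \cite{FHS,ICS}. The first of these uses Gaussian integrals, as we do.

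The point of both our theorems is the case of equality. In the smooth proof of torus rigidity, one deforms the metric in the direction of its Ricci tensor and then applies Bochner's formula. Neither step makes sense here, and we know of no way to deform a metric while keeping control of \eqref{eq:scal}.

\medskip

Let us describe the proof of Theorem~\ref{thm:main}. Let $Y$ be the $\Z^n$-cover of $X$ and $F\colon Y\to\R^n$ a proper Lipschitz map of non-zero degree. We first find a weight on $Y$ which satisfies the sharp logarithmic Sobolev inequality up to the potential $\norm{dF}_1-|F|^2/2$. This step uses no curvature assumption. It is a non-local analogue of the dimension descent of Schoen--Yau with Gromov's $\mu$-bubbles \cite{Gr2}, in which the slices are chosen by matching quantiles, as in Knothe's rearrangement \cite{Kn}. As in \cite{Ma}, a theorem of Bate takes care of the unrectifiable part. A variant of Herbst's argument \cite{Le} then turns \eqref{eq:scal} into a sharp bound for the Fisher information of the weight.

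We apply this to small multiples of an equivariant map $f$ which almost minimizes $\int\norm{df}_1$. In the limit, the bound becomes the case of equality for the harmonic oscillator. This yields a divergence-free orthonormal frame on a subset of $X$ which is a limit of gradients. We integrate the frame to a multivalued, volume-preserving, $1$-Lipschitz map from a flat torus to $X$. Comparing the volumes of balls, as in the proof of Lipschitz-volume rigidity, shows that this map is the inverse of a covering.

\section{Preliminaries}

Open balls are denoted by $B(x,r)$, and $\Ha^N$ is normalized to agree with Lebesgue measure on $\R^N$. For a linear map $L$ between Euclidean spaces, $|L|$ is the Hilbert--Schmidt norm and $\norm{L}_1$ is the sum of the singular values. The latter is dual to the operator norm. If both spaces have dimension $N$, then $N|\det L|^{1/N}\leq\norm{L}_1$.

\subsection{Rectifiability and differentials}

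Let $Y$ be a proper metric space on whose compact subsets $\Ha^N$ is finite. We fix a Borel partition $Y=E\cup P$ into an $N$-rectifiable set $E$ and a purely $N$-unrectifiable set $P$. We let $\mu$ be the restriction of $\Ha^N$ to $E$. Unless stated otherwise, integrals and null sets refer to $\mu$.

Up to a null set, $E$ is a countable union of bi-Lipschitz images of subsets of $\R^N$. The metric differentials of these charts define normed tangent spaces $T_yY$ almost everywhere \cite{Ki,AK}. We assume that $Y$ is infinitesimally Euclidean, so that these norms are Euclidean. A Lipschitz map $\Psi\colon Y\to\R^m$ then has a differential $d_y\Psi$ and a Jacobian $J\Psi(y)$ almost everywhere, and the area formula holds on $E$. A Lipschitz function $u$ has a gradient with $|\nabla u|\leq\Lip(u)$.

A locally bounded measurable vector field $V$ has \emph{divergence} $\dv V\in L^\infty_{\rm loc}$ if
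$$\int\langle V,\nabla u\rangle=-\int u\dv V$$
for all Lipschitz $u$ with compact support. In this case $\dv(uV)=u\dv V+\langle V,\nabla u\rangle$ for every Lipschitz $u$.

We use the following theorem of Bate \cite{Ba} in the form given in \cite[Theorem~2.3]{Ma}.

\begin{theorem}\label{thm:bate}
Let $Y$ be a complete metric space with $\Ha^N(Y)<\infty$, let $P'\subset Y$ be purely $N$-unrectifiable and let $\Psi\colon Y\to\R^m$ be Lipschitz. For every $\epsilon>0$ there is a $(\Lip(\Psi)+\epsilon)$-Lipschitz map $\Psi'$ with $|\Psi'-\Psi|\leq\epsilon$ and $\Ha^N(\Psi'(P'))\leq\epsilon$ which agrees with $\Psi$ at all points at distance at least $\epsilon$ from $P'$.
\end{theorem}

\begin{lemma}\label{lem:bate}
Suppose that $Y$ and $K\subset E$ are compact. Every $L$-Lipschitz map $\Psi\colon Y\to\R^m$ is a uniform limit of $(L+1)$-Lipschitz maps which agree with $\Psi$ on $K$ and send $P$ to an $\Ha^N$-null set.
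\end{lemma}

\begin{proof}
The $(L+1)$-Lipschitz maps that agree with $\Psi$ on $K$ form a complete space in the uniform distance. Convex combinations with $\Psi$ show that those of Lipschitz constant less than $L+1$ are dense. Let $P'\subset P$ be compact and $\epsilon>0$. The maps that send $P'$ to a set of Hausdorff $N$-content less than $\epsilon$ form an open subset, which is dense by Theorem~\ref{thm:bate}. Since $P$ is $\sigma$-compact up to an $\Ha^N$-null set, Baire's theorem gives the claim.
\end{proof}

\subsection{Essential maps and means}

We call a proper map $F\colon Y\to\R^N$ \emph{essential} if every continuous map at bounded distance from $F$ has a zero. Proper maps of non-zero degree on oriented $N$-manifolds are essential, because the degree is invariant under proper homotopies.

A \emph{mean} is a positive linear functional $\mean$ on $L^\infty(\mu)$ with $\mean(1)=1$. The functions with positive essential infimum form an open convex cone. Thus the Hahn--Banach theorem gives the following.

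\begin{lemma}\label{lem:HB}
Let $\mu\neq0$ and let $\mathcal C\subset L^\infty(\mu)$ be a convex cone with $\essinf g\leq0$ for all $g\in\mathcal C$. Then there is a mean which is non-positive on $\mathcal C$.
\end{lemma}

\section{A weighted logarithmic Sobolev inequality}\label{sec:LSI}

In this section, $Y$ is as above and $F\colon Y\to\R^N$ is an essential Lipschitz map with $\int e^{-|F|^2/4}<\infty$. Put
$$\Lambda=\norm{dF}_1-\tfrac12|F|^2.$$
A \emph{test triple} $(\phi,q,\tau)$ consists of a Lipschitz function $\phi$ with compact support, a Borel function $q\geq0$ such that $\int q\leq1$ and $\log q$ is bounded on $\spt\phi$, and a number $\tau>0$. We set
$$D(\phi,q,\tau)=\frac{\phi^2}{\tau}\log\big((2\pi e^2\tau)^{N/2}q\big)-2|\nabla\phi|^2,$$
where the first term is zero if $\phi=0$. On $\R^N$, the sharp logarithmic Sobolev inequality says that $\int D(\phi,q,\tau)\leq0$.

\begin{proposition}\label{prop:weight}
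There is a probability density $w$ on $Y$ with $\int|F|^2w<\infty$ such that every test triple satisfies
\begin{equation}\label{eq:LSI}
\int D(\phi,q,\tau)\,w\leq\int\Lambda\phi^2w.
\end{equation}
\end{proposition}

We begin with a slicing lemma in Euclidean space. Let $\gamma$ be the standard Gaussian density on $\R$ and $\Gamma$ its distribution function.

\begin{lemma}\label{lem:slice}
For every $\theta\in(0,1)$ there is $a_0>0$ with the following property. Let $\Sigma\subset\R^N\times[0,\infty)^m$ be a compact $N$-rectifiable set of finite measure. Denote the coordinates by $(h,k)$ and suppose that $k_1>0$ on $\Sigma$. Let $\Sigma^*\subset\Sigma$ have full measure, and let $q_1,\dots,q_m\geq0$ be Borel functions with $\int_\Sigma q_p\,d\Ha^N\leq1$. Then there are $a_p\in[-a_0,a_0]^N$ and $b_p\in(0,\infty)^N$ such that every zero $z=(h,k)\in\Sigma$ of the linear map $\ell=h-\sum_pk_pa_p$ lies in $\Sigma^*$ and satisfies
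\begin{equation}\label{eq:slice}
\theta^Nq_p(z)\leq\big|\det\ell|_{T_z\Sigma}\big|\prod_{i=1}^N\frac{b_p^i\gamma(a_p^i)}{\sum_lk_lb_l^i},\qquad p=1,\dots,m.
\end{equation}
Here, the approximate tangent plane $T_z\Sigma$ exists and the determinant is not zero.
\end{lemma}

\begin{proof}
Write $\theta=1-3\delta$ and put $a_0=\Gamma^{-1}(1-\delta)$. We describe the first of $N$ steps. For $s\in[\delta,2\delta]$ consider the self-map of $[-a_0,a_0]^m$ with components
$$a\mapsto\Gamma^{-1}\Big(s+\theta\int_{\Sigma\cap\{h^1\leq a\cdot k\}}q_p\,d\Ha^N\Big).$$
It preserves the coordinatewise order and increases with $s$. By Tarski's fixed point theorem it has a greatest fixed point $a(s)$, and $a(s)$ is non-decreasing in $s$. With $\ell_s=h^1-a(s)\cdot k$ we have
\begin{equation}\label{eq:quantile}
\Gamma(a_p(s))=s+\theta\int_{\Sigma\cap\{\ell_s\leq0\}}q_p\,d\Ha^N.
\end{equation}
Since $\gamma\leq1$, it follows that $a_p(s')-a_p(s)\geq s'-s$ for $s'>s$. Hence $\ell_{s'}\leq\ell_s-c(s'-s)$ on $\Sigma$ for some $c>0$. The $\ell_s$ are uniformly Lipschitz, and so
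$$u(z)=\inf\big(\{s:\ell_s(z)\leq0\}\cup\{2\delta\}\big)$$
is a Lipschitz function on $\Sigma$.

Almost every $s\in(\delta,2\delta)$ is a point of differentiability of $a$. For such $s$ put $b=a'(s)\in[1,\infty)^m$. Then $\{u\leq s\}=\{\ell_s\leq0\}$ and $\{u=s\}=\{\ell_s=0\}$. At a point $z$ of the latter set,
$$\ell_{s'}(z')=\ell_s(z')-(s'-s)\big(b\cdot k(z)+o(1)\big)\qquad\text{as }(s',z')\to(s,z).$$
The tangential gradients therefore satisfy $\nabla^\Sigma u=\nabla^\Sigma\ell_s/(b\cdot k)$ on $\{u=s\}$.

By the coarea formula \cite[3.2.22]{Fe}, the following holds for almost every $s$. The slice $\Sigma_1=\{u=s\}$ is $(N-1)$-rectifiable and has finite measure. Moreover, $\Ha^{N-1}$-almost every $z\in\Sigma_1$ lies in $\Sigma^*$ and satisfies $\nabla^\Sigma\ell_s(z)\neq0$ and $T_z\Sigma_1=T_z\Sigma\cap\ker\ell_s$. Let $\Sigma_1^*$ be the set of these points. Differentiating \eqref{eq:quantile}, the coarea formula also gives, for almost every $s$,
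$$\int_{\Sigma_1}q_p^1\,d\Ha^{N-1}\leq1,\qquad\text{where}\quad q_p^1=\frac{\theta q_p\;b\cdot k}{b_p\gamma(a_p(s))\,|\nabla^\Sigma\ell_s|}.$$
Fix such an $s$ and put $a_p^1=a_p(s)$ and $b_p^1=b_p$.

Now repeat this with $\Sigma_1$, $\Sigma_1^*$, $q_p^1$ and the coordinate $h^2$, and so on. After $N$ steps we arrive at $\Sigma_N=\Sigma\cap\{\ell=0\}$. As $\Ha^0$ is the counting measure, $\Sigma_N^*=\Sigma_N$ and $q_p^N\leq1$ at every point. The product of the lengths of the $N$ tangential gradients is $|\det\ell|_{T_z\Sigma}|$. This proves \eqref{eq:slice}.
\end{proof}

We deduce a pointwise form of \eqref{eq:LSI}. In the next lemma and in the proof of the proposition, we also admit triples in which $\phi$ is constant and $q$ is any positive Borel function with $\int q\leq1$.

\begin{lemma}\label{lem:pointwise}
Let $(\phi_p,q_p,\tau_p)$, $p=1,\dots,m$, be triples such that $\phi_1$ is a non-zero constant. Then $\mu\neq0$ and
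$$\essinf\sum_p\big(D(\phi_p,q_p,\tau_p)-\Lambda\phi_p^2\big)\leq0.$$
\end{lemma}

\begin{proof}
Let $Y^*\subset E$ be any set of full measure on which $F$ and the $\phi_p$ are differentiable. Fix $\theta\in(0,1)$ and put
$$\sigma_p=\sqrt{\tau_p},\qquad k_p=\phi_p^2/\sigma_p,\qquad S=\sum_p\phi_p^2.$$
There is $R$ such that $|\sum_pk_pa_p|\leq(R-1)S$ for all $a_p\in[-a_0,a_0]^N$. Consider the Lipschitz map $\Psi=(SF,k_1,\dots,k_m)$ on the compact set $Y_R=\{|F|\leq R\}$.

Let $K\subset Y^*\cap Y_R$ be compact and approximate $\Psi$ by a map $\Psi'$ as in Lemma~\ref{lem:bate}. After composing with a nearest point projection, we may assume that $\Psi'$ takes values in the convex set where all $k_p\geq0$ and $k_1\geq\phi_1^2/\sigma_1$. The set $\Sigma=\Psi'(Y_R)$ is compact, $N$-rectifiable and of finite measure. If the approximation is close enough, then $|S^{-1}\ell\circ\Psi'-F|\leq R$ on $Y_R$ for every $\ell$ as in Lemma~\ref{lem:slice}. This difference extends continuously to $Y$ with the same bound. Since $F$ is essential, every such $\ell$ has a zero on $\Sigma$.

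Let $M$ be a large number. Choosing $K$ so that $\mu(Y_R\setminus K)$ is small, we achieve that $M\Ha^N(\Sigma\setminus\Psi(K))\leq1-\theta$. For almost every $z\in\Psi(K)$, the set $K\cap\Psi^{-1}(z)$ is finite and $d\Psi$ is an isomorphism onto $T_z\Sigma$ at each of its points. Let $\Sigma^*$ consist of these $z$ together with $\Sigma\setminus\Psi(K)$. On $\Sigma^*$ define
$$\tilde q_p(z)=\theta\sum_{y\in K\cap\Psi^{-1}(z)}\frac{q_p(y)}{J\Psi(y)}\quad\text{if }z\in\Psi(K),\qquad\tilde q_p(z)=M\quad\text{otherwise}.$$
By the area formula, Lemma~\ref{lem:slice} applies to the $\tilde q_p$. Let $z\in\Sigma$ be a zero of the resulting map $\ell$.

Suppose that $z\notin\Psi(K)$. Take the geometric mean of \eqref{eq:slice} with weights $k_p/\sum_lk_l$. The inequality of arithmetic and geometric means gives $\theta^NM\leq|\det\ell|_{T_z\Sigma}|\,(\sum_lk_l)^{-N}$. The right side is bounded independently of $K$ and $M$, so this is impossible for large $M$.

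Thus $z=\Psi(y)$ for some $y\in K$. From now on we evaluate everything at $y$. Put $c_p=a_p/\sigma_p$, so that $\ell\circ\Psi=\sum_p\phi_p^2(F-c_p)$. Let $J=|\det d(\ell\circ\Psi)|$ and $\lambda_p^i=J^{1/N}b_p^i/\sum_lk_lb_l^i$. Then
$$\theta^{N+1}q_p\leq\prod_i\lambda_p^i\gamma(a_p^i)\qquad\text{and}\qquad\sum_pk_p\lambda_p^i=J^{1/N}.$$
Using $1+\log t\leq t$ with $t=\sigma_p\lambda_p^i$, we obtain
$$\sum_p\frac{\phi_p^2}{\tau_p}\log\big(\theta^{N+1}(2\pi e^2\tau_p)^{N/2}q_p\big)\leq NJ^{1/N}-\frac12\sum_p\phi_p^2|c_p|^2.$$
By the product rule,
$$NJ^{1/N}\leq\norm{d(\ell\circ\Psi)}_1\leq S\norm{dF}_1+\sum_p\Big(2|\nabla\phi_p|^2+\frac12\phi_p^2|F-c_p|^2\Big).$$
Finally, $\sum_p\phi_p^2(F-c_p)=0$ implies $\sum_p\phi_p^2|c_p|^2=S|F|^2+\sum_p\phi_p^2|F-c_p|^2$. Altogether, the sum in the statement is at most $(N+1)|\log\theta|\sum_p\phi_p^2/\tau_p$ at the point $y\in Y^*$. Since $Y^*$ and $\theta$ were arbitrary, the lemma follows.
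\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
For small $c>0$ the triple $(1,ce^{-|F|^2/4},1)$ is admitted, and $D-\Lambda$ is bounded below for it. We can add it to any family of triples, with $\phi=1$ replaced by an arbitrarily small constant. Hence Lemma~\ref{lem:pointwise} holds without the condition on $\phi_1$. By Lemma~\ref{lem:HB} there is a mean $\mean$ such that $\mean(g)\leq0$ whenever $g\in L^\infty$ is bounded above by a finite sum of functions $D(\phi,q,\tau)-\Lambda\phi^2$.

Let $0<\mu(A)<1$ and $q=ce^{-|F|^2/4}(1+1_A/\mu(A))$, with $c$ small and independent of $A$. Then
$$D(1,q,1)-\Lambda\geq\tfrac14|F|^2+1_A\log(1/\mu(A))-C.$$
Therefore $\mean(1_A)\to0$ as $\mu(A)\to0$, and $\mean(\min\{|F|^2,R\})$ is bounded independently of $R$. It follows that $\mean$ is integration against a probability density $w$ with $\int|F|^2w<\infty$. For a test triple, $D-\Lambda\phi^2$ is bounded, and \eqref{eq:LSI} follows.
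\end{proof}

Next, we bring in the volume of balls. Let
$$G_\tau(p,y)=(2\pi\tau)^{-N/2}e^{-d(p,y)^2/2\tau}.$$
We consider compact sets $K\subset Y$ with
\begin{equation}\label{eq:gauss}
\sup_{p\in K}\int_KG_\tau(p,\cdot)\leq1+o(\tau)\qquad\text{as }\tau\to0.
\end{equation}
In the next lemma, $\Lambda$ may be any locally bounded function.

\begin{lemma}\label{lem:fisher}
Let $K$ satisfy \eqref{eq:gauss} and let $0\leq w\in L^1_{\rm loc}$ satisfy \eqref{eq:LSI}. Let $\chi$ be a Lipschitz function supported in the interior of $K$, and put
$$\rho=\chi^2w,\qquad\beta=\int(2|\nabla\chi|^2+\Lambda\chi^2)\,w.$$
Then there are positive, locally Lipschitz functions $Z_j$ such that
\begin{equation}\label{eq:approx}
\int_K|Z_j-\rho|+|\nabla Z_j-\rho\nabla\log Z_j|\to0,\qquad\limsup_{j\to\infty}\frac12\int|\nabla\log Z_j|^2\rho\leq\beta.
\end{equation}
Moreover, every vector field $V$ that has a divergence satisfies
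\begin{equation}\label{eq:div}
\int\Big(\dv V-\frac12|V|^2\Big)\chi^2w\leq\int(2|\nabla\chi|^2+\Lambda\chi^2)\,w.
\end{equation}
\end{lemma}

\begin{proof}
The case $\rho=0$ is trivial, so we may assume that $\int\rho=1$. Suppose that $\phi$ is supported in $K$ and $\int\phi^2w=1$. Taking $q=(1-\epsilon)\min\{\phi^2w,1/\epsilon\}+\epsilon1_K/\mu(K)$ in \eqref{eq:LSI} and letting $\epsilon\to0$, we get
\begin{equation}\label{eq:entropy}
\int\phi^2w\log(\phi^2w)+\frac N2\log(2\pi e^2\tau)\leq\tau\int(2|\nabla\phi|^2+\Lambda\phi^2)\,w.
\end{equation}
In particular, $\rho\log\rho$ is integrable. As in rate-distortion theory, we define
$$\Phi(\tau)=\max_\nu\int\rho\log\frac Z\rho,\qquad Z=\int_KG_\tau(p,\cdot)\,d\nu(p),$$
where $\nu$ ranges over the probability measures on $K$. The maximum is attained and $\Phi$ is locally Lipschitz. For each $\tau$ fix a maximizer $\nu$. Its first variation shows that $\rho_p=\rho\,G_\tau(p,\cdot)/Z$ is a probability density for $\nu$-almost every $p$. Put
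$$v=\frac1\tau\iint d(p,y)^2\rho_p(y)\,d\mu(y)\,d\nu(p),\qquad I=\frac12\int|\nabla\log Z|^2\rho.$$
Wherever $\Phi$ is differentiable, its derivative can be computed with $\nu$ held fixed. This gives $2\tau\Phi'=v-N$.

Let $\phi_p=\chi(G_\tau(p,\cdot)/Z)^{1/2}$. The $\nu$-average of $G_\tau/Z$ is $1$, and $|\nabla\log G_\tau|\leq d/\tau$. Hence
$$\iint(2|\nabla\phi_p|^2+\Lambda\phi_p^2)\,w\,d\mu\,d\nu\leq\beta+\frac v{2\tau}-I.$$
We also have $\iint\rho_p\log\rho_p\,d\mu\,d\nu=-\frac N2\log(2\pi\tau)-\frac v2-\Phi$. Now apply \eqref{eq:entropy} to $\phi_p$ with $\alpha\tau$ in place of $\tau$, and integrate in $p$. For almost all $\tau$ and all $\alpha>0$ we obtain
\begin{equation}\label{eq:herbst}
\Phi+(1+\alpha)\tau\Phi'\geq\frac N2(1-\alpha+\log\alpha)+\alpha\tau(I-\beta).
\end{equation}

Testing with measures on finite $\epsilon$-nets of $K$ shows that $\liminf_{\tau\to0}\tau\Phi\geq0$. For $\alpha=\tau$ and small $\tau$, \eqref{eq:herbst} gives $(\tau\Phi/(1+\tau))'\geq C\log\tau$. Thus $\Phi\geq C'\log\tau$, and so $\liminf_{\tau\to0}\sqrt\tau\,\Phi\geq0$. For $\alpha=1$, \eqref{eq:herbst} reads
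$$(\sqrt\tau\,\Phi)'\geq\tfrac12\sqrt\tau\,(I-\beta).$$
It follows that $\Phi\geq-\beta\tau/3$. In the same way, if $I\geq\beta+\epsilon$ for all small $\tau$, then $\Phi\geq\epsilon\tau/3$. On the other hand, \eqref{eq:gauss} gives
$$\int_K(\sqrt Z-\sqrt\rho)^2\leq\int_K\Big(\rho\log\frac\rho Z-\rho+Z\Big)\leq-\Phi+o(\tau).$$
We conclude that the left side is $O(\tau)$, and that $\limsup I\leq\beta$ along some sequence $\tau_j\to0$. Let $Z_j$ be the corresponding functions. Then $Z_j\to\rho$ in $L^1(K)$.

It remains to estimate $|\nabla Z-\rho\nabla\log Z|=s|Z-\rho|$, where $s=|\nabla\log Z|$. Since $s\leq\tau^{-5/6}+\tau^{5/3}s^3$, we have
\begin{align*}
s|Z-\rho|&\leq2s\sqrt\rho\,|\sqrt Z-\sqrt\rho|+s(\sqrt Z-\sqrt\rho)_+^2\\
&\leq2s\sqrt\rho\,|\sqrt Z-\sqrt\rho|+\tau^{-5/6}(\sqrt Z-\sqrt\rho)^2+\tau^{5/3}s^3Z.
\end{align*}
By Jensen's inequality, $s^3Z\leq\int(d/\tau)^3G_\tau\,d\nu\leq C\tau^{-3/2}\int G_{2\tau}\,d\nu$. So along $\tau_j$ the integrals over $K$ of all three terms tend to zero. This proves \eqref{eq:approx}.

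For \eqref{eq:div} we may multiply $V$ by a cutoff function and assume that it is supported in $K$. Then
$$\int\rho\dv V=-\lim_j\int\langle V,\nabla Z_j\rangle=-\lim_j\int\langle V,\nabla\log Z_j\rangle\rho\leq\frac12\int|V|^2\rho+\beta.\qedhere$$
\end{proof}

\section{Proof of the main theorem}

Throughout this section, $X$ is an infinitesimally Euclidean metric $n$-manifold with $\scal(X)\geq0$. In particular, $\Ha^n(X)<\infty$. We start with the last step of the argument, which is a form of Lipschitz-volume rigidity for correspondences.

\begin{lemma}\label{lem:cover}
Let $M$ be a flat $n$-torus or $S^n$, and let $\fm$ be a non-zero finite measure on $X\times M$ with support $R$. Assume the following.
\begin{enumerate}
\item If $u=e^{-\lambda d(x_0,\cdot)}$ with $x_0\in X$ and $\lambda>0$, if $\eta\geq0$ is smooth on $M$, and if $\zeta$ is a Killing field with $|\zeta|\leq1$, then
$$\Big|\int u(x)\,\zeta\eta(z)\,d\fm\Big|\leq\lambda\int u(x)\eta(z)\,d\fm.$$
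\item $\int_M\#\{x\in B:(x,z)\in R\}\,d\Ha^n(z)\leq\Ha^n(B)$ for every ball $B\subset X$.
\end{enumerate}
Then $R$ is the graph of a covering map $g\colon X\to M$. Moreover, for every $\epsilon>0$ and all sufficiently close $x,x'\in X$,
\begin{equation}\label{eq:almost}
d(x,x')\leq d(g(x),g(x'))\leq(1+\epsilon)\,d(x,x').
\end{equation}
\end{lemma}

\begin{proof}
We first prove a lifting property: if $(x,z)\in R$ and $z'\in M$, then there is $(x',z')\in R$ with $d(x,x')\leq d(z,z')$. Choose $\zeta$ as in (1) whose flow $\varphi$ takes $z'$ to $z$ in time $t=d(z,z')$. Let $\eta\geq0$ be supported in $B(z,\epsilon)$ with $\eta(z)>0$, and take $x_0=x$. By (1) and Gr\"onwall's inequality,
$$\int u\cdot(\eta\circ\varphi_t)\,d\fm\geq e^{-\lambda t}\int u\eta\,d\fm\geq c\,e^{-\lambda(t+\epsilon)},$$
where $c>0$ does not depend on $\lambda$. Letting $\lambda\to\infty$, we see that $R$ meets $B(x,t+2\epsilon)\times B(z',\epsilon)$. The lifting property follows by compactness. Consequently, if $(x,z)\in R$, then the integrand in (2) for $B=B(x,r)$ is at least $1$ on $B(z,r)$.

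Let $(x,z),(x',z')\in R$ and $s>0$. Suppose that $d(x,x')\leq s$ and $d(z,z')>(1+\epsilon)s$. Then (2) gives
$$\Ha^n(B(x,2s))\geq\Ha^n\big(B(z,2s)\cup B(z',s)\big)\geq(1+c_\epsilon)\,\omega_n(2s)^n$$
for small $s$ and some $c_\epsilon>0$. This contradicts \eqref{eq:scal} if $s$ is small. Hence $R$ is the graph of a continuous map $g$ on a compact set $X_0\subset X$, and the upper bound in \eqref{eq:almost} holds on $X_0$.

Next, suppose that $g(x)=g(x')=z$ and $d(x,x')=2s>0$. The integrand in (2) for $B(x,3s)$ is at least $1$ on $B(z,3s)$ and at least $2$ on $B(z,s)$. This again contradicts \eqref{eq:scal} if $s$ is small. So $g$ is injective on sets of small diameter. The lifting property now gives the lower bound in \eqref{eq:almost} and shows that $g$ is open. Thus $g\colon X_0\to M$ is a covering and $X_0$ is a closed $n$-manifold. By invariance of domain, $X_0=X$.
\end{proof}

If $M$ is flat and $\Ha^n(B(x,r))\leq\omega_nr^n$ for all $x$ and all $r<r_0$, then the same proof gives \eqref{eq:almost} with $\epsilon=0$.

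\medskip

From now on, suppose that there is a map $X\to\R^n/\Z^n$ of non-zero degree. After approximation we may assume that it is $L$-Lipschitz for some $L$. Let $Y\subset X\times\R^n$ be the pullback of the covering $\R^n\to\R^n/\Z^n$, with the metric $\max\{d(x,x'),|v-v'|/L\}$. Then $\Z^n$ acts on $Y$ by isometries and $Y\to X$ is a local isometry. Integrating \eqref{eq:scal} in $r$ shows that every compact subset of $Y$ satisfies \eqref{eq:gauss}.

We identify functions and vector fields on $X$ with their lifts to $Y$. Divergence-free fields lift to divergence-free fields. Let $f_0\colon Y\to\R^n$ be the second projection, and let $\mathcal F$ be the set of maps $f_0+u$ with $u\colon X\to\R^n$ Lipschitz. For $f\in\mathcal F$ the differential $df$ is defined on $X$, and Section~\ref{sec:LSI} applies to every positive multiple of $f$.

Fix a Lipschitz function $\phi_0$ with compact support on $Y$ such that the translates of $\phi_0^2$ sum to $1$. Suppose that $0\leq w\in L^1(X)$ satisfies \eqref{eq:LSI} on $Y$ with $\Lambda=1$. For $A\subset X$, test with $\phi_0$, $\tau=1$ and $q=c(1+1_A/\mu(A))$ on $\spt\phi_0$. This gives
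\begin{equation}\label{eq:UI}
\log\frac1{\mu(A)}\int_Aw\leq C\int_Xw,
\end{equation}
with $C$ independent of $w$ and $A$.

Let $\cP$ be the set of non-negative $w\in L^1(X)$ which satisfy \eqref{eq:LSI} on $Y$ with $\Lambda=0$. This is a closed convex cone. In the absence of a Poincar\'e inequality we cannot conclude that its elements are constant. The following lemma is a substitute.

\begin{lemma}\label{lem:finite}
There are finitely many disjoint sets $A_i\subset X$ of positive measure such that every element of $\cP$ is a linear combination of the $1_{A_i}$. If $U$ is a bounded divergence-free field on $X$, then so is $1_{A_i}U$.
\end{lemma}

\begin{proof}
Let $w\in\cP$. For large $k$, let $\chi$ be a $C/k$-Lipschitz function which equals $1$ on $\{|f_0|\leq k\}$ and vanishes outside $\{|f_0|\leq2k\}$. Lemma~\ref{lem:fisher} applies with $\beta\leq Ck^{n-2}$. A fixed compact set $K\subset Y$ has at least $ck^n$ translates inside $\{|f_0|\leq k\}$, and they have bounded overlap. Selecting a good translate for each $k$, we obtain positive, locally Lipschitz functions $Z_k$ with
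$$\int_K|Z_k-w|+|\nabla Z_k-w\nabla\log Z_k|+|\nabla\log Z_k|^2w\to0.$$
In particular, $\int_K|\nabla Z_k|\to0$. Thus $\int w\dv V=0$ for every compactly supported field $V$ that has a divergence. Taking $V=\phi_0^2uU$ with $u$ Lipschitz on $X$, we find $\int_Xw\langle U,\nabla u\rangle=0$.

Let $\psi\in C_c^\infty(0,\infty)$ and let $(\phi,q,\tau)$ be a test triple with $\spt\phi\subset K$. We have $|\nabla\psi(Z_k)|\leq C|\nabla\log Z_k|$. So applying \eqref{eq:LSI} to $\phi\,\psi(Z_k)$ and passing to the limit shows that $\psi(w)^2w\in\cP$. By approximation, $1_{\{w\in I\}}\in\cP$ for every compact interval $I\subset(0,\infty)$, including single points.

By \eqref{eq:UI}, sets $A$ with $0\neq1_A\in\cP$ have measure bounded away from zero. Hence every $w\in\cP$ takes finitely many values. Choose a disjoint family $A_i$ of such sets with the largest possible number of members. If $1_A\in\cP$, then the level sets of $1_A+\sum_i2i\,1_{A_i}$ at positive values also have their indicators in $\cP$. By maximality, $A$ is a union of some of the $A_i$. This proves the lemma.
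\end{proof}

The next lemma is where the sharp constants of Section~\ref{sec:LSI} are needed.

\begin{lemma}\label{lem:frame}
There are a set $A\subset X$ with $\mu(A)>0$ and a measurable field of linear isometries $W_x\colon\R^n\to T_xX$, $x\in A$, such that $1_AWe$ is divergence-free for every $e\in\R^n$. Moreover, there are a flat torus $M$ and Lipschitz maps $g_j\colon X\to M$ with
$$\int_A|dg_j\,W-\mathrm{id}|\to0.$$
\end{lemma}

\begin{proof}
The infimum of $\int_X\norm{df}_1$ over $\mathcal F$ is the $L^1$-distance from $df_0$ to the subspace of differentials $du$. By duality there is a measurable field $W_x\colon\R^n\to T_xX$ of operator norm at most $1$ such that every $We$ is divergence-free and $\int_X\tr(df\,W)$ equals this infimum for all $f\in\mathcal F$. Let $0<\epsilon<1$ and choose $f\in\mathcal F$ such that the non-negative function
$$r=\norm{df}_1-\tr(df\,W)$$
has integral at most $\epsilon$. In what follows, $C$ does not depend on $\epsilon$.

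For $\delta>0$, let $w_\delta$ be the density given by Proposition~\ref{prop:weight} for $F=\delta^2f$. With $\xi=\delta f$ we have
$$\Lambda=\delta^2\big(\norm{df}_1-\tfrac12|\xi|^2\big).$$
Let $U$ be a bounded divergence-free field on $X$ and $\eta\in C_c^\infty(\R^n)$. Apply \eqref{eq:div} to $V=0$ and to $V=\delta(W\xi+\eta(\xi)U)$. Since $\int|\xi|^2w_\delta<\infty$, we may let $\chi\to1$. We obtain
\begin{gather}
\frac12\int|\xi|^2w_\delta\leq\int\norm{df}_1w_\delta,\label{eq:moment}\\
\int\Big(\nabla\eta(\xi)\cdot df(U)+\frac12|\xi|^2-\frac12|W\xi+\eta(\xi)U|^2\Big)w_\delta\leq\int rw_\delta.\label{eq:osc}
\end{gather}

\emph{Step 1: the limit $\delta\to0$.} Let $\Pi_\delta$ be the image of $w_\delta\mu$ in $X\times\R^n$ under the covering map and $\xi$. By \eqref{eq:moment}, a subsequence converges weakly to a probability measure $\Pi$. The density of the $X$-marginal of $\Pi_\delta$ is the sum of the translates of $w_\delta$. For small $\delta$ it satisfies \eqref{eq:LSI} with $\Lambda=1$, and so these densities are uniformly integrable by \eqref{eq:UI}. The convergence therefore also holds against products of a function in $L^\infty(X)$ and a bounded continuous function of $\xi$.

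Given a test triple $(\phi,q,\tau)$, translate it by an element of $\Z^n$, multiply the translate of $\phi$ by $\eta(\xi)$ and apply \eqref{eq:LSI}. Then sum over $\Z^n$. Since $|\nabla(\eta\circ\xi)|=O(\delta)$ and $\Lambda\leq O(\delta^2)$, we find in the limit that the $X$-marginal of $\eta^2\Pi$ has a density in $\cP$. As $\eta$ was arbitrary, Lemma~\ref{lem:finite} shows that
\begin{equation}\label{eq:product}
\Pi=\sum_i(1_{A_i}\mu)\otimes\pi_i
\end{equation}
for measures $\pi_i$ on $\R^n$ of mass at most $1/\mu(A_i)$. Consequently,
$$\lim\int rw_\delta\leq C\epsilon,\qquad\lim\int\norm{df}_1w_\delta\leq C,\qquad\int|\xi|^2\,d\Pi\leq C.$$

Let $O\subset\R^n$ be a bounded open convex set of volume $|O|<1$, and put
$$q=c\,\delta^ne^{-|\xi|^2/2}\big(1+1_O(\xi)/|O|\big).$$
By convergence of Riemann sums, $\int_Yq\leq1$ for small $\delta$, where $c>0$ depends only on $n$ and $\mu(X)$. Use this $q$ and $\tau=\delta^{-2}$ in \eqref{eq:LSI} and let $\phi\to1$. As $\delta\to0$ we get
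\begin{equation}\label{eq:spread}
\Pi(X\times O)\log(1/|O|)\leq C.
\end{equation}

Now suppose that $U$ vanishes outside one of the $A_i$ and that $\int_Xdf_0(U)=0$. Then also $\int_Xdf(U)=0$. By \eqref{eq:product}, the first term in \eqref{eq:osc} tends to zero. Since $|W\xi|\leq|\xi|$, lower semicontinuity gives
\begin{equation}\label{eq:limit}
\frac12\int\big(|\xi|^2-|W\xi|^2\big)\,d\Pi\leq\int\Big(\eta\langle W\xi,U\rangle+\frac12\eta^2|U|^2\Big)d\Pi+C\epsilon.
\end{equation}

\emph{Step 2: the limit $\epsilon\to0$.} The sets $A_i$ and the field $W$ do not depend on $\epsilon$. The second moments of the $\pi_i$ are bounded, so a subsequence converges weakly. We obtain a probability measure of the form \eqref{eq:product} which satisfies \eqref{eq:spread}, and \eqref{eq:limit} with $\epsilon=0$. Choose $i$ with $\pi_i\neq0$ and put $A=A_i$. By \eqref{eq:spread}, $\pi_i$ gives no mass to hyperplanes.

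For $U=0$, \eqref{eq:limit} says that for almost every $x\in A$ the linear subspace $\{\xi:|W_x\xi|=|\xi|\}$ has full $\pi_i$-measure. Thus $W_x$ is an isometry. By Lemma~\ref{lem:finite}, the fields $1_AWe$ are divergence-free.

Next, let $U$ be as in \eqref{eq:limit} and vanish outside $A$. Replacing $\eta$ by small multiples of either sign shows that $\xi\cdot\int_AW^*U=0$ for $\pi_i$-almost all $\xi$. Hence $\int_AW^*U=0$. The fields $U$ in question are exactly the bounded fields on $A$ which annihilate the components of $df_0$ and the differentials of all Lipschitz functions on $X$. By the Hahn--Banach theorem, there are matrices $L_j$ and Lipschitz maps $u_j\colon X\to\R^n$ with
$$L_j\,df_0+du_j\to W^*\quad\text{in }L^1(A).$$
Composing with $W$ and integrating gives $L_j\int_Adf_0\,W\to\mu(A)\,\mathrm{id}$. So the matrix $\int_Adf_0\,W$ is invertible, and $L_j$ converges to an invertible matrix $L_\infty$. The maps $L_\infty f_0+u_j$ descend to the required maps $g_j$ into $M=\R^n/L_\infty\Z^n$.
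\end{proof}

We do not know that the maps $g_j$ converge. Instead, we pass to the limit in their inverses, using the Calder\'on--Zygmund argument behind Allard's constancy lemma \cite{Al}; see also \cite{DR}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A$, $W$, $M$ and $g_j$ be as in Lemma~\ref{lem:frame}. After passing to a subsequence, $(\mathrm{id},g_j)_\#(1_A\mu)$ converges weakly to a measure $\fm$ on $X\times M$. We check the assumptions of Lemma~\ref{lem:cover}.

Let $u$ be Lipschitz on $X$. For $\eta$ smooth on $M$ and $e\in\R^n$ we have
$$0=\int_A\big\langle We,\nabla(u\cdot\eta\circ g_j)\big\rangle=\int_A\eta(g_j)\langle We,\nabla u\rangle+\int_Au\,\nabla\eta(g_j)\cdot dg_j\,We.$$
In other words, the measures $\nu_j=g_{j\#}(u1_A\mu)$ and $b_j=g_{j\#}(W^*\nabla u\,1_A\mu)$ satisfy
\begin{equation}\label{eq:allard}
\nabla\nu_j=b_j+\dv S_j
\end{equation}
on $M$, where the $S_j$ are matrix-valued measures whose total variation tends to zero. For $u=e^{-\lambda d(x_0,\cdot)}$ we have $|\nabla u|\leq\lambda u$, and (1) follows in the limit.

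For $u=1$, \eqref{eq:allard} shows that the $M$-marginal of $\fm$ is $Q\Ha^n$ for a constant $Q>0$. For general $u$ it then shows that the limit of $\nu_j$ has a $Q\Lip(u)$-Lipschitz density $\bar u$. Therefore $\bar u(z)=\int u\,d\fm_z$ defines a weakly continuous family of measures $\fm_z$ of mass $Q$ on $X$, and this family disintegrates $\fm$.

We claim that each $\fm_z$ is a sum of unit point masses. Choose $\epsilon_j\to0$ such that the sets $E_j=\{x\in A:|dg_j\,W-\mathrm{id}|\leq\epsilon_j\}$ satisfy $\mu(A\setminus E_j)\to0$. Put
$$v_j(z)=\sum_{x\in E_j\cap g_j^{-1}(z)}u(x).$$
Since $W$ is isometric, $Jg_j$ is uniformly close to $1$ on $E_j$. By the area formula, $v_j\Ha^n-\nu_j\to0$ in total variation. Thus \eqref{eq:allard} also holds for $v_j$, after a change of $S_j$, and
$$v_j=c_j+\Delta^{-1}\dv b_j+\Delta^{-1}\dv\dv S_j,$$
where $c_j$ is the average of $v_j$. The first two terms are precompact in $L^1(M)$, because the $b_j$ are bounded measures. The last term is an integrable function and tends to zero as a distribution. It also tends to zero in measure, by the weak $(1,1)$ estimate applied to mollifications of $S_j$. It follows that $v_j\to\bar u$ in measure.

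Apply this to a countable set of Lipschitz functions which contains $1$ and is dense in $C(X)$. Along a subsequence, for almost every $z$, the counting measures of $E_j\cap g_j^{-1}(z)$ converge weakly to $\fm_z$. Hence $Q$ is an integer and $\fm_z$ is a sum of $Q$ unit point masses. By continuity this holds for all $z$, which proves the claim.

The set $\{(x,z):\fm_z(\{x\})\geq1\}$ is closed and has full measure, so it contains the support of $\fm$. Since $\int_M\fm_z(B)\,d\Ha^n(z)=\mu(A\cap B)$, assumption (2) holds as well. Lemma~\ref{lem:cover} now provides a covering $g\colon X\to M$. With the pulled back metric, $X$ is a flat torus. By \eqref{eq:almost}, this metric defines the same lengths and the same Hausdorff measure as $d$.
\end{proof}

\section{The sphere}

In this section, $n\geq3$ and $X$ is as in Theorem~\ref{thm:sphere}. We first bound the differential of any map of non-zero degree from below. As in \cite{WWXZ}, we compare the cone over $X$ with Euclidean space.

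\begin{lemma}\label{lem:trace}
If $f\colon X\to S^n$ is Lipschitz and has non-zero degree, then $\mu\neq0$ and $\esssup\norm{df}_1\geq n$.
\end{lemma}

\begin{proof}
Suppose not. After shrinking $X$ slightly, we may assume that $\norm{df}_1\leq n-\delta$ almost everywhere for some $\delta>0$, and that balls of radius less than some $r_0$ have at most the volume of the corresponding balls in $S^n$. Let $Y$ be the Euclidean cone over $X$, with the metric
$$d((s,x),(t,x'))^2=s^2+t^2-2st\cos\min\{d(x,x'),\pi\},$$
and put $N=n+1$. Then $\Ha^N$ is finite on compact sets.

Let $X=E\cup P$ as before. The set $(0,\infty)\times P$ is purely $N$-unrectifiable. Indeed, the $X$-component of a bi-Lipschitz chart has degenerate metric differential almost everywhere, because $\Ha^N(X)=0$. So the $t$-component has non-zero gradient almost everywhere. If the chart had positive measure, then one of its level sets would give an $n$-rectifiable subset of $P$ of positive measure. Thus the rectifiable part of $Y$ is $(0,\infty)\times E$. It has Euclidean tangent spaces and carries the measure $t^n\,dt\,d\mu$.

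Compact sets that avoid the vertex satisfy \eqref{eq:gauss}. To see this, note that $G_\tau$ is non-increasing in $d(x,x')$. Hence the region $d(x,x')<r_0$ contributes at most as much as in $\R^N$, while the contribution of the rest is exponentially small.

The map $F(t,x)=tf(x)$ is essential because $f$ is not null-homotopic, and $\Lambda\leq N-\delta-t^2/2$. Let $w$ be given by Proposition~\ref{prop:weight}. For a smooth positive function $g$ of $t>0$, consider
$$V=(t-g'/g)\,\partial_t,\qquad\chi=g^{-1/2},\qquad\mathcal Lg=g''+(n/t-t)g'.$$
Using $\dv(v(t)\partial_t)=v'+nv/t$, we compute
\begin{equation}\label{eq:hardy}
\dv V-\frac12|V|^2-\Lambda\geq\delta-\frac{\mathcal Lg}g+\frac{2\chi'^2}{\chi^2}.
\end{equation}
Let $\psi\geq0$ be smooth with compact support and equal to $1$ on $[0,1]$. Put
$$g(t)=1+\epsilon\int_t^\infty s^{-3}e^{s^2/2}\psi(s)\,ds.$$
On $(0,1]$ we have $\mathcal Lg=(n-3)g'/t\leq0$. So $\mathcal Lg\leq\delta/2$ everywhere if $\epsilon$ is small. Moreover, $\chi$ is bounded and Lipschitz, and it tends to zero at the vertex.

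Apply \eqref{eq:div} to $V$ and to the functions $(\chi-1/j)_+\min\{1,(2-t/j)_+\}$, and let $j\to\infty$. By \eqref{eq:hardy} and Fatou's lemma,
$$\int\Big(\frac\delta2\chi^2+2\chi'^2\Big)w\leq\int2\chi'^2w<\infty.$$
This is a contradiction.
\end{proof}

By the lemma, a $1$-Lipschitz map of non-zero degree minimizes $\esssup|df|$ in its homotopy class. Rigidity follows from the first variation of this problem.

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $f\colon X\to S^n$ be $1$-Lipschitz and of non-zero degree. Let $v\colon X\to\R^{n+1}$ be Lipschitz with $v\perp f$. The radial projection of $f+\epsilon v$ to $S^n$ is homotopic to $f$, and its differential has norm at most $|df+\epsilon\,dv|$. By Lemma~\ref{lem:trace} and the Cauchy--Schwarz inequality, $\esssup|df+\epsilon\,dv|^2\geq n$. Since $|df|^2\leq n$, letting $\epsilon\downarrow0$ gives
$$\essinf\big(c(n-|df|^2)-\langle df,dv\rangle\big)\leq0$$
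for every $c\geq0$. Lemma~\ref{lem:HB} yields a mean $\mean$ with
$$\mean(n-|df|^2)=0\qquad\text{and}\qquad\mean(\langle df,dv\rangle)=0$$
for all such $v$. Define a probability measure $\fm$ on $X\times S^n$ by $\int\psi\,d\fm=\mean(\psi(\cdot,f))$ for continuous $\psi$. It is supported in the graph of $f$. Thus assumption (2) of Lemma~\ref{lem:cover} follows from the coarea inequality \cite[2.10.25]{Fe}.

Let $u$, $\eta$ and $\zeta$ be as in assumption (1), and take $v=u\,\eta(f)\,\zeta(f)$. Since $\zeta$ is the restriction of a skew-symmetric linear map,
$$\langle df,dv\rangle=\eta(f)\,\langle df(\nabla u),\zeta(f)\rangle+u\,\langle df\,df^*\nabla\eta(f),\zeta(f)\rangle.$$
The first term is at most $\lambda u\,\eta(f)$ in absolute value. The singular values of $df$ are at most $1$, so the second term differs from $u\,(\zeta\eta)(f)$ by at most $C(n-|df|^2)$. Applying $\mean$ gives (1).

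By Lemma~\ref{lem:cover}, $f$ is a covering of $S^n$ and hence a homeomorphism. By \eqref{eq:almost} its inverse is locally $1$-Lipschitz, and therefore $1$-Lipschitz because $S^n$ is geodesic. Thus $f$ is an isometry.
\end{proof}

\end{document}
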